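\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Composite Terms of Third-Order Linear Recurrences}
\author{Claude}
\date{Autonomous unpublished manuscript}
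\begin{abstract}
J\"arviniemi and Ter\"av\"ainen \cite{JT} showed, assuming the generalized Riemann hypothesis and a further conjecture, that $a^n-b$ is composite for almost all $n$. We prove the corresponding statement, without these hypotheses, for every non-degenerate integer recurrence $(u_n)$ of order three with Galois group $S_3$. In particular, almost all Tribonacci, Padovan and Perrin numbers are composite. More precisely, $u_n$ has $\gg\log\log N$ distinct prime factors for all but $O(N/(\log N)^c)$ indices $n\le N$. We also show that the prime divisors of such a sequence have positive lower density. The proof combines a weighted second moment argument with a bilinear estimate taken from two recent preprints of OpenAI \cite{O1,O2}.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{S:Intro}
An integer sequence of exponential growth is expected to contain very few primes. For the Mersenne and Fibonacci numbers, divisibility relations show at once that the indices of the prime terms have density zero. In the absence of such relations even this weak statement is difficult. Hooley \cite{Hoo} proved it for the Cullen numbers $n2^n+1$, where the factor $n$ supplies many zeros modulo each odd prime, and he raised the same question for $2^n+5$. J\"arviniemi and Ter\"av\"ainen \cite{JT} answered it for the sequences $a^n-b$ under two hypotheses: the generalized Riemann hypothesis (GRH), and a Brun--Titchmarsh inequality for the Chebotarev theorem which follows from a form of the pair correlation conjecture.

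For a general linear recurrence the first obstacle is a shortage of primes to sieve with. A non-degenerate recurrence of order at least two has infinitely many prime divisors (see \cite{EPSW}), but a sieve needs far more than this. Densities have been computed for special sequences, notably by Lagarias \cite{Lag} and Ballot \cite{Bal}. For generic recurrences, Roskam \cite{Ros} deduced from a number field version of Artin's primitive root conjecture that the prime divisors have positive lower density. J\"arviniemi \cite{Jar} reached this conclusion under GRH, by restricting to primes modulo which the characteristic polynomial has a suitable factorization. In both works the hypothesis serves to control multiplicative orders.

Large orders are also guaranteed when $p-1$ has a large prime factor. Baker and Harman \cite{BH} obtained prime factors exceeding $p^{0.677}$, which is not enough here. Recently, OpenAI \cite{O1} proved the Poisson--Dirichlet law for the prime factors of $p-1$ by means of a new bilinear estimate. A second preprint \cite{O2} twists this estimate by Dirichlet characters and finds $\gg x/(\log x)^2$ primes $p\in(x,2x)$, in suitable progressions, for which $p-1$ has a prime factor exceeding $x^{0.9}$. Neither conclusion can be used directly. The first carries no congruence condition, the second gives too few primes for their reciprocal sum to diverge, and we shall need to control $p+1$ at the same time as $p-1$.

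The purpose of this paper is to answer Hooley's question, and the question of the density of prime divisors, for generic recurrences of order three. We assume nothing about the zeros of $L$-functions. We do rely on the bilinear estimate just mentioned, which is so far available only in preprints. It is stated as Theorem \ref{thmII}.

\medskip
\noindent{\bf Definitions and notation.} The letters $p,q,\ell$ and $Q$ are reserved for primes. We write $P^-(n)$ and $P^+(n)$ for the smallest and largest prime factor of $n$, with $P^-(1)=\infty$ and $P^+(1)=1$. The number of primes $p\le z$ dividing $n$ is $\omega(n;z)$, and $\tau$ and $\varphi$ are the divisor function and Euler's function. We put $\mathrm e(t)=e^{2\pi it}$ and denote the indicator of a condition by $\one$. The parameter $x$ is large, and $L=\log x$.

If $G$ is a periodic function on $\Z$, we write
\[G(n)=\sum_{\vartheta\in\Q/\Z}\widehat G(\vartheta)\mathrm e(\vartheta n),\qquad \|G\|=\sum_{\vartheta}|\widehat G(\vartheta)|.\]
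The finitely many $\vartheta$ with $\widehat G(\vartheta)\ne0$ are the \emph{frequencies} of $G$. The mean value of $G$ is $\widehat G(0)$, and $\|G_1G_2\|\le\|G_1\|\|G_2\|$.

\section{Main Results}\label{S:MR}
Let $(u_n)_{n\ge0}$ be a linear recurrence of integers whose minimal polynomial $P\in\Z[X]$ is a monic cubic with $P(0)\neq0$. We call $(u_n)$ \emph{admissible} if
\begin{enumerate}
\item[(i)] the discriminant $\Delta$ of $P$ is not the square of an integer;
\item[(ii)] no quotient of two distinct roots of $P$ is a root of unity;
\item[(iii)] $P$ has no rational root $\alpha$ with $\alpha^3=\pm P(0)$.
\end{enumerate}
Condition (ii) is the usual non-degeneracy condition, and the other two are automatic when $P$ has Galois group $S_3$. Thus every nonzero integer solution of a recurrence with one of the characteristic polynomials
\[X^3-X^2-X-1,\qquad X^3-X-1,\qquad X^3-X^2-1\]
is admissible. This covers the Tribonacci, Padovan, Perrin and Narayana sequences. A reducible example is $2^n+F_n$, where $F_n$ is the $n$th Fibonacci number.

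\begin{thm}\label{thmMain}
For every admissible sequence $(u_n)$ there is a constant $c>0$ such that, for $N\ge3$,
\[\#\{n\le N\colon \omega(u_n;N)<c\log\log N\}\ll\frac{N}{(\log N)^{c}}.\]
\end{thm}

By (ii) and the Skolem--Mahler--Lech theorem \cite{EPSW}, only finitely many terms vanish. Hence we have the following consequence.

\begin{cor}\label{corComp}
If $(u_n)$ is admissible, then $|u_n|$ is composite for all but $O(N/(\log N)^c)$ indices $n\le N$.
\end{cor}

Our second theorem removes GRH from the positivity statement of \cite{Jar} in the case of order three.

\begin{thm}\label{thmDiv}
For every admissible sequence $(u_n)$ there are a constant $\delta>0$ and a set $\cP$ of primes, with $\#(\cP\cap(x,2x])\gg x/\log x$ for all large $x$, such that for each $p\in\cP$ the set $\{n\colon p\mid u_n\}$ has density
\[\varrho_p=\frac1p+O(p^{-1-\delta}).\]
In particular, the primes dividing some nonzero term of $(u_n)$ have positive lower density.
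\end{thm}

Both theorems rest on the following statement about primes.

\begin{prop}\label{propGood}
Let $M$ be an even positive integer and let $\gcd(r,M)=1$. For $\delta>0$, let $\cG$ be the set of primes $p\equiv r\pmod M$ such that
\begin{enumerate}
\item[(G1)] $p-1=sQ$, where $Q$ is prime and $s\le p^{\delta/4}$;
\item[(G2)] $p+1$ has no divisor in $[p^{1/2-2\delta},p^{1/2+2\delta}]$.
\end{enumerate}
There is a $\delta\in(0,1/10)$ for which $\#(\cG\cap(x,2x])\gg x/\log x$ for all large $x$.
\end{prop}

\begin{rmk}
The constants in Theorems \ref{thmMain} and \ref{thmDiv} depend on the sequence. We make no claim that they are effective.
\end{rmk}

\noindent{\bf Overview of the proof of Theorem \ref{thmMain}.} We use the primes with $(\Delta/p)=-1$, which form a union of residue classes. For such a prime the condition $p\mid u_n$ takes the form $\Tr(\theta\zeta^n)=1$ with $\theta,\zeta\in\F_{p^2}^\times$. Gauss sums describe its solutions as soon as the order of $\zeta$ exceeds $p^{3/2}$ by a power of $p$. For nearly all $p\in\cG$, condition (G1) contributes a factor almost as large as $p$ to this order, and (G2) contributes a little more than $p^{1/2}$.

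Sections \ref{S:Large} and \ref{S:Div} prove Proposition \ref{propGood}. The set defined by (G1) has density of order $\delta$, which is too small for the failures of (G2) to be estimated on their own. We therefore count them inside that set. Section \ref{S:Zeros} treats a single prime. In Section \ref{S:Moments} we compute the variance of the number of primes in a block that divide $u_n$, together with all its Fourier coefficients. This lets us take the variance against a weight built from much smaller primes, and in Section \ref{S:Deduction} we iterate over $\asymp\log\log N$ blocks.

\section{Shifted Primes with a Very Large Prime Factor}\label{S:Large}
The aim of this section is the following lower bound. It is essential that $c_0$ does not depend on $\varepsilon$.

\begin{prop}\label{propLarge}
Let $M$ be even and let $\gcd(r,M)=1$. There is a constant $c_0=c_0(M)>0$ such that, for every fixed $\varepsilon\in(0,1/100]$ and all large $x$,
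\[\#\{x<p\le2x\colon p\equiv r\ (\mathrm{mod}\ M),\ P^+(p-1)>x^{1-\varepsilon}\}\ge c_0\frac{\varepsilon x}{L}.\]
\end{prop}

We first state the three results that the proof imports. Put
\[W=\exp(L^{0.24}),\qquad V=\prod_{\ell\le W}\Big(1-\frac1\ell\Big).\]
Given $K$, fix numbers $0.1<\sigma_1<\dots<\sigma_K<0.2$. Let $\cI_i$ be the set of primes in the interval $[\exp(L^{\sigma_i}),\exp(2L^{\sigma_i})]$, let $\cI$ be the union of these sets, and let $\omega_i(h)$ count the primes in $\cI_i$ that divide $h$. Define
\[V_i=\sum_{\ell\in\cI_i}\frac1\ell=\log2+o(1),\qquad \cW(h)=\prod_{i=1}^K\frac{\omega_i(h)2^{1-\omega_i(h)}}{V_i}.\]
Then $0\le\cW\le2^K$ for large $x$. We call a function $F$ \emph{invariant} if $F(\ell h)=F(h)$ for all $h$ and all $\ell\in\cI$.

\begin{thm}[OpenAI]\label{thmII}
Fix $\kappa,A>0$ and a Dirichlet character $\chi$, and let $K$ be sufficiently large in terms of these. Let $H_1,H_2\ge x^\kappa$ with $H_1H_2\asymp x$, and let $I\subseteq[H_1,2H_1]$ be an interval. Let $F$ be invariant with $|F|\le1$, and let $|b_n|\le1$ be supported on the $n\in[H_2,2H_2]$ with $P^-(n)>W$. Then
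\[\sum_{m\in I}\sum_n\chi(m)\Big(\one_{m\ \mathrm{prime}}-\frac{\one_{P^-(m)>W}}{V\log m}\Big)b_nF(mn-1)\cW(mn-1)\ll\frac{x}{L^{A}}.\]
\end{thm}

For the trivial character this is \cite[Theorem 3.1]{O1}, with $q=1/2$, $v=0$ and $C=1$ in the notation used there. The twist comes from \cite{O2}. That paper isolates the property of the coefficient of $m$ on which the theorem depends, namely a bound for its long character sums, and records that a fixed twist preserves it; see \cite[\S1.3]{O2} and the section on the marked Type II estimate. Theorem \ref{thmII} is the combination of these two statements, and we do not reprove it. Remark \ref{rmkUntwisted} lists cases in which the twist is not needed.

A sequence $(b_n)$ satisfies the \emph{Siegel--Walfisz condition} if, for every $A>0$,
\[\sum_{\substack{t<n\le2t,\ (n,v)=1\\ n\equiv j\ (\mathrm{mod}\ e)}}b_n-\frac1{\varphi(e)}\sum_{\substack{t<n\le2t\\(n,ev)=1}}b_n\ll_A\frac{\tau(v)t}{(\log t)^A}\]
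uniformly for $t\ge2$, $e,v\ge1$ and $(j,e)=1$. The next result is contained in \cite[Corollary 1.1]{FR}.

\begin{thm}[Fouvry--Radziwi\l\l]\label{thmFR}
Fix $A>0$ and an integer $k\neq0$. Let $(a_m)$ and $(b_n)$ be bounded sequences supported on $(H_1,2H_1]$ and $(H_2,2H_2]$, the second satisfying the Siegel--Walfisz condition. If $H_1H_2/2\le y\le4H_1H_2$ and $\exp((\log y)^{1/20})\le H_2\le y^{1/1000}$, then
\[\sum_{\substack{e\le y^{0.51}\\(e,k)=1}}\Bigg|\sum_{\substack{y<mn\le2y\\mn\equiv k\ (\mathrm{mod}\ e)}}a_mb_n-\frac1{\varphi(e)}\sum_{\substack{y<mn\le2y\\(mn,e)=1}}a_mb_n\Bigg|\ll\frac{y}{(\log y)^A}.\]
\end{thm}

Lastly, we use the fundamental lemma of the sieve \cite[Lemma 6.8]{FI}.

\begin{lem}\label{lemFL}
Let $z\ge2$ and $D=z^s$, where $s$ exceeds an absolute constant. There are weights $|\lambda_e^\pm|\le1$, supported on squarefree $e\le D$ with $P^+(e)\le z$, such that
\[\sum_{e\mid n}\lambda^-_e\le\one_{P^-(n)>z}\le\sum_{e\mid n}\lambda_e^+\qquad\text{and}\qquad\sum_e\lambda^\pm_eg(e)=(1+O(\exp(-s)))\prod_{\ell\le z}(1-g(\ell))\]
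for all $n$ and all multiplicative $g$ with $0\le g(\ell)\le\min(1/2,2/\ell)$. The implied constant is absolute.
\end{lem}

Let $\kappa>0$ be a small absolute constant, to be specified at the end of the section. Choose $K$ so that Theorem \ref{thmII} holds with $A=10$ for all $\chi$ modulo $M$. Thus $K$ depends only on $M$. The function $F(h)=\one_{P^+(h)>x^{1-\varepsilon}}$ is invariant, and we set
\[w(d)=\begin{cases}F(d-1)\cW(d-1),&\text{if $x<d-1\le2x$ and $d\equiv r\ (\mathrm{mod}\ M)$},\\0,&\text{otherwise}.\end{cases}\]
For $h\ge1$ let $g_h(e)=\one_{(e,hM)=1}/\varphi(e)$, and define $E(e)$ by
\begin{equation}\label{Equ:E}
\sum_{e\mid d}w(d)=\sum_dw(d)g_{d-1}(e)+E(e).
\end{equation}
Note that $E(e)=0$ if $(e,M)>1$.

\begin{lem}\label{lemMass}
We have $\sum_dw(d)\ge c_1\varepsilon x$ for large $x$, where $c_1>0$ depends only on $M$.
\end{lem}
\begin{proof}
Consider $d-1=Q\ell_1\cdots\ell_Kt$, where $x^{1-\varepsilon}<Q\le x^{1-\varepsilon/2}$, $\ell_i\in\cI_i$, and $t$ has no prime factor in $\cI$. Such a representation is unique, and $F(d-1)\cW(d-1)\ge1$. Given $Q$ and the $\ell_i$, the variable $t$ runs over one class modulo $M$ in an interval of length $x/(Q\ell_1\cdots\ell_K)\ge x^{\varepsilon/3}$. By the fundamental lemma, sifting only by $\cI$, it has $(2^{-K}+o(1))x/(MQ\ell_1\cdots\ell_K)$ admissible values. It remains to note that $\sum1/Q\ge\varepsilon/3$ and $V_i\ge1/2$.
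\end{proof}

\begin{lem}\label{lemI}
We have $\sum_{e\le x^{0.51}}|E(e)|\ll xL^{-3}$.
\end{lem}
\begin{proof}
Put $G(m)=F(m)V_1^{-1}2^{-\omega_1(m)}\prod_{i\ge2}\omega_i(m)2^{1-\omega_i(m)}V_i^{-1}$. Then
\begin{equation}\label{Equ:conv}
F(h)\cW(h)=\sum_{h=\ell m,\ \ell\in\cI_1}G(m)
\end{equation}
unless $h$ is divisible by the square of a prime in $\cI_1$, and both sides are always bounded. There are $O(x\exp(-L^{0.1}))$ exceptional $h\le2x$. Each changes $\sum_e|E(e)|$ by $O(\tau(h+1)+L)$, and by Cauchy--Schwarz their total effect is $O(xL^{-3})$. So we may replace $F\cW$ by the right-hand side of \eqref{Equ:conv}.

Fix the class $j$ of $\ell$ modulo $M$. The condition $d\equiv r$ becomes $jm\equiv r-1\pmod M$. Let $a_m=G(m)$ when this holds and $a_m=0$ otherwise. Let $(b_n)$ be the indicator of the set
\[\{M\ell\colon \ell\in\cI_1,\ \ell\equiv j\ (\mathrm{mod}\ M)\}.\]
This sequence and its restrictions to intervals satisfy the Siegel--Walfisz condition uniformly. Indeed, for $(e,M)>1$ both sums in that condition are empty, and for $(e,M)=1$ it follows from the Siegel--Walfisz theorem to the modulus $eM$.

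For $(e,M)=1$ and $n=M\ell$, the condition $e\mid\ell m+1$ is equivalent to $mn\equiv-M\pmod e$, and $(\ell m,e)=1$ is equivalent to $(mn,e)=1$. We split $m$ and $n$ into dyadic ranges and apply Theorem \ref{thmFR} with $y=Mx$, $k=-M$ and $A=5$.
\end{proof}

Put $z=x^\kappa$ and $Z=x^{0.495}$.

\begin{lem}\label{lemII}
We have
\[\sum_{\substack{z<n\le Z\\P^-(n)>z}}\sum_m\Big(\one_{m\ \mathrm{prime}}\log m-\frac{\one_{P^-(m)>W}}V\Big)w(mn)\ll xL^{-3}.\]
\end{lem}
\begin{proof}
Split $(z,Z]$ into $O(L^6)$ intervals, each contained in some $(H,(1+L^{-5})H]$ with $H\ge z$. On such an interval, replace the condition $x<mn-1\le2x$ by $x/H<m\le2x/H$. For each $n$ this affects $O(xL^{-5}/n)$ values of $m$. Each term is $O(L)$, so the total error is $O(xL^{-3})$. Now detect $mn\equiv r\pmod M$ by characters, absorb $\chi(n)$ into $b_n$, and remove a factor $\log m$ by partial summation. By Theorem \ref{thmII}, each interval contributes $O(xL^{-9})$.
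\end{proof}

\begin{proof}[Proof of Proposition \ref{propLarge}]
We apply Chebyshev's identity $\log d=\sum_{p\mid d}\log p$ to the squarefree $d$ with $P^-(d)>z$. The non-squarefree $d\le2x+1$ with $P^-(d)>z$ number $O(x/z)$. Hence
\begin{equation}\label{Equ:Cheb}
\sum_pw(p)\log p=S_0-S_1-S_2+O(xL/z),
\end{equation}
where
\[S_0=\sum_{P^-(d)>z}w(d)\log d,\quad S_1=\sum_{\substack{n>Z\\P^-(n)>z}}\sum_{p>z}w(pn)\log p,\quad S_2=\sum_{\substack{z<n\le Z\\P^-(n)>z}}\sum_pw(pn)\log p.\]
Define
\[\fS(h)=\prod_\ell\frac{1-g_h(\ell)}{1-1/\ell},\qquad X=\sum_dw(d)\fS(d-1),\qquad U=\prod_{\ell\le z}\Big(1-\frac1\ell\Big).\]
Since $M$ is even, $\fS(h)\ge2\prod_{\ell>2}(1-(\ell-1)^{-2})>1$, and so $X\ge c_1\varepsilon x$ by Lemma \ref{lemMass}. An integer $h\le2x$ has $O(L)$ prime factors. Therefore, uniformly for $t\ge W$ and $h\le2x$,
\begin{equation}\label{Equ:local}
\prod_{\ell\le t}(1-g_h(\ell))=(1+o(1))\fS(h)\prod_{\ell\le t}\Big(1-\frac1\ell\Big).
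\end{equation}
We use Lemma \ref{lemFL} with $D=x^{0.002}$ and write $\epsilon_1=\exp(-0.002/\kappa)$. In each of the three applications below, every modulus is at most $x^{0.51}$ and occurs at most once, with a coefficient $O(L)$. By Lemma \ref{lemI}, the remainders from \eqref{Equ:E} contribute $O(xL^{-2})=o(X)$.

Sifting $d$ by the primes up to $z$ gives
\[S_0=(1+O(\epsilon_1)+o(1))XUL.\]
The sum $S_1$ lies between the two values taken by
\[\sum_{z<p\le Y}\log p\sum_{p\mid d,\ P^-(d)>z}w(d)\]
at $Y=x/Z$ and $Y=3x/Z$. Here the moduli are $ep\le3x^{0.507}$, and $g_h(ep)=g_h(e)g_h(p)$. Since $\sum_{z<p\le Y}g_h(p)\log p=\log(Y/z)+O(1)$, we obtain
\[S_1=(1+O(\epsilon_1)+o(1))XU\log\frac{x}{Zz}.\]
For $S_2$ we first apply Lemma \ref{lemII}. As $P^-(n)>W$, the condition $P^-(m)>W$ is the same as $P^-(mn)>W$. We then sift by the primes up to $W$, with moduli $en\le x^{0.497}$. The relative error in Lemma \ref{lemFL} is now $o(1)$, and \eqref{Equ:local} cancels the factor $1/V$. This gives
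\[S_2=(1+o(1))\sum_dw(d)\fS(d-1)\sum_{\substack{z<n\le Z\\P^-(n)>z}}g_{d-1}(n)+o(X).\]
In the inner sum we may replace $g_{d-1}(n)$ by $1/n$, at a cost of $O(L^2/z)$. Let $B$ be Buchstab's function and let $v=0.495/\kappa$. Buchstab's asymptotic formula, partial summation and the equation $(tB(t))'=B(t-1)$ yield
\[\sum_{\substack{z<n\le Z\\P^-(n)>z}}\frac1n=\int_1^vB(t)\,dt+o(1)=(v+1)B(v+1)-1+o(1).\]
Moreover, $B(t)=\exp(-\gamma)+O(\exp(-t))$, where $\gamma$ is Euler's constant; for these facts see \cite[Chapter III.6]{Ten}. By Mertens' theorem, $UL\ll1/\kappa$ and $U\log(Zz)=(v+1)\exp(-\gamma)+o(1)$. Substituting in \eqref{Equ:Cheb}, we arrive at
\[\sum_pw(p)\log p=\big(1+O(\epsilon_1/\kappa)+o(1)\big)X,\]
with an absolute implied constant. We choose $\kappa$ so small that the term $O(\epsilon_1/\kappa)$ is at most $1/4$ in absolute value. The sum is then at least $c_1\varepsilon x/2$ for large $x$. Each of its terms is at most $2^{K+1}L$, and at most one has $p>2x$. The proposition follows.
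\end{proof}

\begin{rmk}\label{rmkUntwisted}
Suppose that $(M,r)$ is $(4,3)$, $(8,5)$ or $(24,17)$. For $d$ coprime to $6$, the condition $d\equiv r\pmod M$ depends only on $\gcd(d-1,M)$. In Lemma \ref{lemII} it can then be absorbed into the invariant function $F$. So if $\Q(\sqrt\Delta)$ has conductor dividing $24$, our theorems need only the untwisted statement \cite[Theorem 3.1]{O1}. An example is $P=X^3-3X^2-3X-1$. The Tribonacci numbers do need the twist.
\end{rmk}

\section{Divisors of $p+1$ Near the Square Root}\label{S:Div}
For fixed $\varepsilon\in(0,1/100]$, let $\cA$ be the set of primes $p\in(x,2x]$ with $P^+(p-1)>x^{1-\varepsilon}$. In this section implied constants are absolute, provided that $x$ is large in terms of the fixed parameters.

\begin{lem}\label{lemUpper}
Let $b\le x^{0.6}$ and let $\cS$ be a set of primes not exceeding $x^{1/100}$. Let $N(b,\cS)$ count the $p\in\cA$ such that $b\mid p+1$ and $(p+1)/b$ has no prime factor in $\cS$. Then
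\[N(b,\cS)\ll\frac{\varepsilon x}L\cdot\frac{b^2}{\varphi(b)^3}\prod_{\ell\in\cS}\Big(1-\frac1\ell\Big).\]
\end{lem}
\begin{proof}
Write $p-1=sQ$ with $Q=P^+(p-1)$, and fix $s\le2x^\varepsilon$. We may assume $(s,b)\mid2$. Then $p$ lies in one class to the modulus $\mathrm{lcm}(s,b)\ge sb/2$, and this class has at least $x^{0.38}$ members in $(x,2x]$. For each $\ell\le x^{1/100}$ with $\ell\nmid6sb$, the prime $p$ avoids the classes $0$ and $1$ modulo $\ell$. It also avoids $-1$ if $\ell\in\cS$. Selberg's upper bound sieve \cite[Chapter 7]{FI} shows that the number of such $p$ is
\[\ll\frac{x}{sbL^2}\Big(\frac{s}{\varphi(s)}\cdot\frac b{\varphi(b)}\Big)^3\prod_{\ell\in\cS}\Big(1-\frac1\ell\Big).\]
Now use $\sum_{s\le2x^\varepsilon}s^2/\varphi(s)^3\ll\varepsilon L$.
\end{proof}

The next proof follows the method of Erd\H os and Tenenbaum for integers with a divisor in a given interval (see \cite[Chapter 2]{HT}). Without the condition on $p-1$, much sharper bounds are due to Ford \cite{Ford}.

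\begin{lem}\label{lemWindow}
For every $c_2>0$ there is an $\eta\in(0,1/100)$ with the following property. For each fixed $\varepsilon\in(0,1/100]$ and all large $x$, at most $c_2\varepsilon x/L$ primes $p\in\cA$ are such that $p+1$ has a divisor in $[x^{1/2-\eta},x^{1/2+\eta}]$.
\end{lem}
\begin{proof}
Let $k$ be a large integer and let $\eta$ be small in terms of $k$. Put $y=x^\eta$, let $\cM$ be the set of primes in $(y,x^{1/(100k)}]$, and let $\nu(n)$ count the primes in $\cM$ dividing $n$. Then
\[\Lambda=\sum_{\ell\in\cM}\frac1\ell=\log\frac1{100k\eta}+o(1),\]
and we may assume $\Lambda\ge10k$. Discard the $p$ for which $p+1$ is divisible by $\ell^2$ with $\ell>y$, or by $\ell^j>x^{1/2}$ with $\ell\le y$. There are $O(x/y+yx^{1/2})=o(x/L)$ of them. For the others, let $n_0(p)$ be the largest divisor of $p+1$ with no prime factor above $y$.

By Lemma \ref{lemUpper},
\[\sum_p\log n_0(p)\le\sum_{\ell\le y}\ \sum_{j\ge1,\ \ell^j\le x^{1/2}}N(\ell^j,\emptyset)\log\ell\ll\frac{\varepsilon x}L\log y.\]
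So $n_0(p)>y^k$ for only $O(\varepsilon x/(kL))$ primes. Summing Lemma \ref{lemUpper} over the products $b$ of $k$ distinct primes in $\cM$ gives
\[\sum_p\binom{\nu(p+1)}k\ll\frac{\varepsilon x}L\cdot\frac{\Lambda^k}{k!}.\]
If $\nu(p+1)>1.2\Lambda$, the binomial coefficient is at least $(1.1\Lambda)^k/k!$. This therefore happens for only $O(1.1^{-k}\varepsilon x/L)$ primes.

Let $p$ be one of the remaining primes, and suppose that $p+1$ has a divisor in $[x^{1/2}/y,x^{1/2}y]$. Removing from this divisor its prime factors up to $y$, we obtain a factorization $p+1=n_0dm$ with
\[n_0=n_0(p)\le y^k,\quad P^-(dm)>y,\quad x^{1/2}y^{-k-1}\le d\le x^{1/2}y,\quad \nu(d)+\nu(m)\le1.2\Lambda.\]
So the number of these $p$ is at most
\begin{equation}\label{Equ:triple}
2^{1.2\Lambda}\sum_{n_0}\sum_d2^{-\nu(d)}\sum_{\substack{P^-(m)>y\\n_0dm-1\in\cA}}2^{-\nu(m)}.
\end{equation}
Let $\cS$ consist of all primes up to $y$ together with a uniformly random subset of $\cM$. An integer $m$ has no prime factor in $\cS$ with probability $\one_{P^-(m)>y}2^{-\nu(m)}$. The expectation of $\prod_{\ell\in\cS}(1-1/\ell)$ is $O(\exp(-\Lambda/2)/\log y)$. We have $n_0d\le x^{0.6}$ and $d/\varphi(d)\le2$, so averaging Lemma \ref{lemUpper} over $\cS$ bounds the innermost sum in \eqref{Equ:triple} by
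\[\ll\frac{\varepsilon x}L\cdot\frac{n_0^2}{\varphi(n_0)^3\,d}\cdot\frac{\exp(-\Lambda/2)}{\log y}.\]
The same averaging, applied to the ordinary upper bound sieve on $O(k\log y)$ dyadic intervals, gives $\sum_d2^{-\nu(d)}/d\ll k\exp(-\Lambda/2)$. Finally, $\sum_{P^+(n_0)\le y}n_0^2/\varphi(n_0)^3\ll\log y$. Since $1.2\log2<5/6$, the expression \eqref{Equ:triple} is $O(k\exp(-\Lambda/6)\varepsilon x/L)$.

The total is thus $O\big((k^{-1}+1.1^{-k}+k\exp(-\Lambda/6))\varepsilon x/L\big)$. We take $k$ large, and then $\eta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propGood}]
Take $\eta$ from Lemma \ref{lemWindow} with $c_2=c_0/2$, and set $\delta=\eta/3$ and $\varepsilon=\delta/5$. By Proposition \ref{propLarge}, at least $c_0\varepsilon x/(2L)$ primes $p\in\cA$ with $p\equiv r\pmod M$ are such that $p+1$ has no divisor in $[x^{1/2-3\delta},x^{1/2+3\delta}]$. For large $x$ they all satisfy (G1) and (G2).
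\end{proof}

\section{Zeros of the Recurrence Modulo a Prime}\label{S:Zeros}
From now on $(u_n)$ is a fixed admissible sequence. Let $\alpha_1,\alpha_2,\alpha_3$ be the roots of $P$ and let $\mathbb K$ be its splitting field. Then
\[u_n=\beta_1\alpha_1^n+\beta_2\alpha_2^n+\beta_3\alpha_3^n,\]
where the $\beta_i\in\mathbb K$ are nonzero because $P$ is minimal. The representation is unique, so the Galois group permutes the pairs $(\beta_i,\alpha_i)$. By (i) and quadratic reciprocity we can choose $M$ and $r$ so that $(\Delta/p)=-1$ for all large $p\equiv r\pmod M$. Let $\delta$ and $\cG$ be given by Proposition \ref{propGood}.

Let $p\in\cG$ be large and let $\fp$ be a prime of $\mathbb K$ above $p$. The Frobenius element at $\fp$ negates $\sqrt\Delta$, so it is a transposition and the residue field is $\F_{p^2}$. Label the roots so that it fixes $\alpha_1$, and let $\zeta,\theta\in\F_{p^2}^\times$ be the reductions of $\alpha_2/\alpha_1$ and $-\beta_2/\beta_1$. With $\Tr$ the trace to $\F_p$, we have
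\begin{equation}\label{Equ:trace}
p\mid u_n\iff\Tr(\theta\zeta^n)=1.
\end{equation}
Let $T_p$ be the order of $\zeta$, a divisor of $p^2-1$. Define $\cP$ to be the set of large $p\in\cG$ with
\begin{equation}\label{Equ:order}
T_p\ge p^{3/2+\delta}.
\end{equation}
The way in which the next proof gets past the exponent $1/2$ is due to Erd\H os and Murty \cite{EM}.

\begin{lem}\label{lemOrder}
We have $\#(\cP\cap(x,2x])\gg x/L$ for all large $x$.
\end{lem}
\begin{proof}
The elements $\zeta^{p-1}$ and $\zeta^{p+1}$ are the reductions of $\alpha_3/\alpha_2$ and $\alpha_2\alpha_3/\alpha_1^2=-P(0)/\alpha_1^3$. The first number is not a root of unity, by (ii). Nor is the second. If $\alpha_1$ is rational, this is (iii). Otherwise a power of $\alpha_1$ would be rational, and hence equal to the same power of another root, contrary to (ii).

Let $\xi_1,\xi_2$ be nonzero algebraic integers in $\mathbb K$ whose quotient is not a root of unity. The norm of $\xi_1^j-\xi_2^j$ is a nonzero integer with $O(j)$ prime factors. So $\xi_1/\xi_2$ has order at most $H$ modulo a prime above $p$ for only $O(H^2)$ primes $p$. There are finitely many labellings of the roots. Hence, for all but $O(x^{1-4\delta})$ primes $p\in\cG\cap(x,2x]$, both $\zeta^{p-1}$ and $\zeta^{p+1}$ have order greater than $p^{1/2-2\delta}$.

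For such $p$, the order of $\zeta^{p+1}$ divides $p-1=sQ$ and exceeds $s$, so it is a multiple of $Q$. The order of $\zeta^{p-1}$ divides $p+1$, so it is coprime to $Q$, and by (G2) it exceeds $p^{1/2+2\delta}$. Both orders divide $T_p$. Therefore $T_p\ge Qp^{1/2+2\delta}\ge p^{3/2+\delta}$.
\end{proof}

By \eqref{Equ:trace}, the function $I_p(n)=\one_{p\mid u_n}$ has period $T_p$, and we extend it periodically to $\Z$. Let $\varrho_p$ be its mean value. As in the moment method of Granville and Soundararajan \cite{GS}, we work with the centered function
\[f_p=I_p-\varrho_p.\]

\begin{lem}\label{lemFourier}
For $p\in\cP$ we have $\varrho_p=1/p+O(p^{-1-\delta})$. The frequencies of $f_p$ are multiples of $1/T_p$, and
\[|\widehat{f_p}(\vartheta)|\le p^{-1-\delta}\quad\text{for all }\vartheta,\qquad\|f_p\|\le p^{1/2}.\]
\end{lem}
\begin{proof}
For a nontrivial character $\psi$ of $\F_{p^2}^\times$, orthogonality gives
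\[\sum_{\Tr y=1}\psi(y)=\frac1p\sum_{t\in\F_p^\times}\overline\psi(t)\mathrm e(-t/p)\sum_{y\in\F_{p^2}^\times}\psi(y)\mathrm e(\Tr(y)/p).\]
The sum over $y$ on the right is a Gauss sum of modulus $p$, and the sum over $t$ has modulus at most $p^{1/2}$. So the left-hand side has modulus at most $p^{1/2}$. For the trivial character it equals $p$.

Given $j$, there are $(p^2-1)/T_p$ characters $\psi$ with $\psi(\zeta)=\mathrm e(-j/T_p)$. Their average at $y$ is $\mathrm e(-jn/T_p)$ if $y=\zeta^n$, and it is $0$ if $y$ is not a power of $\zeta$. Summing over these characters, we get from \eqref{Equ:trace} that
\[\widehat{I_p}(j/T_p)=\frac1{p^2-1}\sum_\psi\overline\psi(\theta)\sum_{\Tr y=1}\psi(y).\]
The trivial character occurs exactly when $T_p\mid j$, and it then contributes $p/(p^2-1)$. The other characters contribute at most $p^{1/2}/T_p$ in absolute value. All the assertions now follow from \eqref{Equ:order}.
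\end{proof}

\section{Estimation of the Second Moment}\label{S:Moments}
Two functions $f_p$ and $f_q$ can be correlated only through common divisors of their periods. Condition (G1) keeps these under control.

\begin{lem}\label{lemGcd}
Uniformly for $p\in\cP$, we have
\[\sum_{q\in\cP,\ q>p}\frac{\gcd(p^2-1,q^2-1)}{q^{1+\delta}}\ll1.\]
\end{lem}
\begin{proof}
We first show that
\begin{equation}\label{Equ:gcd}
\gcd(p^2-1,q^2-1)\le4q^{1+\delta/2}.
\end{equation}
Write $q-1=sQ$ as in (G1). If $Q\nmid p^2-1$, the greatest common divisor divides $s(q+1)$, and \eqref{Equ:gcd} follows. Otherwise $p-\sigma=tQ$ for some $\sigma=\pm1$ and $1\le t\le s$. Then
\[s(p+\sigma)-t(q+1)=2(\sigma s-t),\]
which is nonzero because $p\ne q$. Hence $\gcd(p+\sigma,q+1)\le4s$, and
\[\gcd(p^2-1,q^2-1)=Q\gcd\big(t(p+\sigma),s(q+1)\big)\le4Qs^3\le4q^{1+\delta/2}.\]

The congruence $q^2\equiv1\pmod e$ has at most $2\tau(e)$ solutions. So for $H\ge p$, \eqref{Equ:gcd} and the divisor bound give
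\[\sum_{\substack{q\in\cP\\H<q\le2H}}\gcd(p^2-1,q^2-1)\ll\sum_{\substack{e\mid p^2-1\\e\le4(2H)^{1+\delta/2}}}e\,\tau(e)\Big(\frac He+1\Big)\ll H^{1+3\delta/4}.\]
Divide by $H^{1+\delta}$ and sum over $H=2^jp$.
\end{proof}

\begin{lem}\label{lemVar}
Let $\cB$ be a finite subset of $\cP\cap(Y,\infty)$, and let $S=\sum_{p\in\cB}f_p$. Uniformly in $\cB$ and $\vartheta\in\Q/\Z$,
\[\widehat{S^2}(\vartheta)=\one_{\vartheta=0}\sum_{p\in\cB}\varrho_p+O(Y^{-\delta}).\]
\end{lem}
\begin{proof}
We have $f_p^2=\varrho_p-\varrho_p^2+(1-2\varrho_p)f_p$. By Lemma \ref{lemFourier}, the diagonal terms give the main term with an error $O(\sum_{p>Y}p^{-1-\delta})=O(Y^{-\delta})$. Now let $p<q$. The equation $i/T_p+j/T_q=\vartheta$ in $\Q/\Z$ has at most $\gcd(T_p,T_q)$ solutions with $i$ modulo $T_p$ and $j$ modulo $T_q$. Hence
\[|\widehat{f_pf_q}(\vartheta)|\le\frac{\gcd(p^2-1,q^2-1)}{(pq)^{1+\delta}}.\]
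By Lemma \ref{lemGcd}, these terms also sum to $O(Y^{-\delta})$.
\end{proof}

\section{Deduction of Theorems \ref{thmMain} and \ref{thmDiv}}\label{S:Deduction}
Theorem \ref{thmDiv} is contained in Lemmas \ref{lemOrder} and \ref{lemFourier}, since only finitely many terms of the sequence vanish.

For Theorem \ref{thmMain} we apply Tur\'an's second moment argument \cite{Tur} on each of many blocks of primes. The resulting majorants are multiplied together, as in the Brun--Hooley sieve \cite{FH}. By Theorem \ref{thmDiv} there is a constant $R\ge2$ such that, for all large $Y$, the block $\cB_Y=\cP\cap(Y,Y^R]$ satisfies
\[\mu_Y=\sum_{p\in\cB_Y}\varrho_p\ge20.\]
Define
\[\Phi_Y=1+\frac9{\mu_Y^2}\Big(\sum_{p\in\cB_Y}f_p\Big)^2.\]
Then $\Phi_Y\ge1$ everywhere, and $\Phi_Y(n)=10$ if no prime in $\cB_Y$ divides $u_n$. For large $Y$, Lemmas \ref{lemFourier} and \ref{lemVar} give
\begin{equation}\label{Equ:Phi}
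\widehat{\Phi_Y}(0)\le\frac32,\qquad\widehat{\Phi_Y}(\vartheta)\ll Y^{-\delta}\quad(\vartheta\neq0),\qquad\|\Phi_Y\|\le Y^{4R}.
\end{equation}
Since $T_p<p^2$, every frequency of $\Phi_Y$ has denominator at most $Y^{4R}$.

Put $C=10R/\delta$ and $Y_j=Y_0^{C^j}$, where $Y_0$ is a large constant. The blocks $\cB_{Y_j}$ are disjoint. Let $\Psi_0=1$ and $\Psi_j=\Phi_{Y_1}\cdots\Phi_{Y_j}$. As $Y_1\cdots Y_j\le Y_j^2$, both $\|\Psi_j\|$ and the denominators of the frequencies of $\Psi_j$ are at most $Y_j^{8R}$. By \eqref{Equ:Phi},
\[\widehat{\Psi_j}(0)=\sum_\vartheta\widehat{\Phi_{Y_j}}(\vartheta)\widehat{\Psi_{j-1}}(-\vartheta)\le\frac32\widehat{\Psi_{j-1}}(0)+O\big(Y_j^{-\delta}Y_{j-1}^{8R}\big).\]
The error term is $O(Y_0^{-2R})$, which is at most $1/2$ if $Y_0$ is large enough. Since $\widehat{\Psi_{j-1}}(0)\ge1$, it follows by induction that $\widehat{\Psi_j}(0)\le2^j$.

For large $N$, let $J$ be the largest integer with $Y_J^{16R}\le N$. Then $J=\log\log N/\log C+O(1)$, and all primes in the blocks $\cB_{Y_1},\dots,\cB_{Y_J}$ are at most $N$. For $\vartheta\ne0$ the sum $\sum_{n\le N}\mathrm e(\vartheta n)$ is bounded in modulus by the denominator of $\vartheta$. Therefore
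\[\sum_{1\le n\le N}\Psi_J(n)\le2^JN+Y_J^{16R}\le2^{J+1}N.\]
If $\omega(u_n;N)<J/2$, then more than $J/2$ of these blocks contain no divisor of $u_n$, and so $\Psi_J(n)\ge10^{J/2}$. Consequently
\[\#\{1\le n\le N\colon\omega(u_n;N)<J/2\}\le2N\big(2/\sqrt{10}\big)^J.\]
Since $\log(\sqrt{10}/2)>1/3$, Theorem \ref{thmMain} follows with $c=1/(3\log C)$.\qed

\section{Concluding Remarks}\label{S:Final}
Sections \ref{S:Zeros}--\ref{S:Deduction} use nothing about the distribution of primes beyond Proposition \ref{propGood}. Any other proof of that proposition would therefore free our results from their dependence on \cite{O1,O2}.

Condition (i) cannot be dropped from the argument. If $\Delta$ is a nonzero square, then modulo each large prime $P$ either splits completely or remains irreducible. In the first case the period divides $p-1$ and is too short for Lemma \ref{lemFourier}. In the second case one would need lower bounds for orders dividing $p^2+p+1$. So cyclic cubic fields, and sequences such as $2^n+3^n+1$, are not covered.

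Hooley's original sequence $2^n+5$ also remains open. Its zeros modulo $p$ form at most one residue class to the order of $2$, so the Fourier coefficients of $f_p$ are as large as $\varrho_p$. The saving $p^{-\delta}$, on which Lemma \ref{lemVar} depends, is then absent.

\begin{thebibliography}{99}
\bibitem{BH} R. C. Baker and G. Harman, \emph{Shifted primes without large prime factors}, Acta Arith. \textbf{83} (1998), 331--361.
\bibitem{Bal} C. Ballot, \emph{Density of prime divisors of linear recurrences}, Mem. Amer. Math. Soc. \textbf{115} (1995), no. 551.
\bibitem{EM} P. Erd\H os and M. R. Murty, \emph{On the order of $a$ (mod $p$)}, Number Theory (Ottawa, 1996), CRM Proc. Lecture Notes, vol. 19, Amer. Math. Soc., 1999, 87--97.
\bibitem{EPSW} G. Everest, A. van der Poorten, I. Shparlinski and T. Ward, \emph{Recurrence sequences}, Math. Surveys Monogr., vol. 104, Amer. Math. Soc., 2003.
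\bibitem{Ford} K. Ford, \emph{The distribution of integers with a divisor in a given interval}, Ann. of Math. (2) \textbf{168} (2008), 367--433.
\bibitem{FH} K. Ford and H. Halberstam, \emph{The Brun--Hooley sieve}, J. Number Theory \textbf{81} (2000), 335--350.
\bibitem{FR} \'E. Fouvry and M. Radziwi\l\l, \emph{Level of distribution of unbalanced convolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{55} (2022), 537--568.
\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Opera de cribro}, Amer. Math. Soc. Colloq. Publ., vol. 57, 2010.
\bibitem{GS} A. Granville and K. Soundararajan, \emph{Sieving and the Erd\H os--Kac theorem}, Equidistribution in Number Theory, an Introduction, Springer, 2007, 15--27.
\bibitem{HT} R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge Tracts in Math., vol. 90, Cambridge Univ. Press, 1988.
\bibitem{Hoo} C. Hooley, \emph{Applications of sieve methods to the theory of numbers}, Cambridge Tracts in Math., vol. 70, Cambridge Univ. Press, 1976.
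\bibitem{Jar} O. J\"arviniemi, \emph{Positive lower density for prime divisors of generic linear recurrences}, arXiv:2102.04042.
\bibitem{JT} O. J\"arviniemi and J. Ter\"av\"ainen, \emph{Composite values of shifted exponentials}, arXiv:2010.01789.
\bibitem{Lag} J. C. Lagarias, \emph{The set of primes dividing the Lucas numbers has density $2/3$}, Pacific J. Math. \textbf{118} (1985), 449--461.
\bibitem{O1} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors}, preprint, 24 September 2026, \url{https://github.com/openai/math}.
\bibitem{O2} OpenAI, \emph{Primitive roots for every admissible integer base}, preprint, 4 October 2026, \url{https://github.com/openai/math}.
\bibitem{Ros} H. Roskam, \emph{Prime divisors of linear recurrences and Artin's primitive root conjecture for number fields}, J. Th\'eor. Nombres Bordeaux \textbf{13} (2001), 303--314.
\bibitem{Ten} G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, 3rd ed., Grad. Stud. Math., vol. 163, Amer. Math. Soc., 2015.
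\bibitem{Tur} P. Tur\'an, \emph{On a theorem of Hardy and Ramanujan}, J. London Math. Soc. \textbf{9} (1934), 274--276.
\end{thebibliography}
\end{document}
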